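\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\sa}{\mathsf a}
\newcommand{\Gin}{G^{\mathrm{in}}}

\begin{document}

\title{Global Existence and Thermalization for the Landau--Coulomb Equation near Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with Coulomb interaction on $\RR^3\times\RR^3$ for small, smooth, spatially localized data with polynomial or exponential velocity tails. No symmetry and no closeness to a Maxwellian are assumed. We prove that the solution is global and that its density decays like $t^{-3}$. Collisions are not a perturbation of free transport in this problem. Along each ray $x=ty$, the solution follows the homogeneous Landau flow in the variable $x-tv$, and it converges to a Gaussian in that variable. Our approach combines bounds for this resonant flow at each fixed $y$ with a slowly growing top-order energy. Stability of vacuum for the Landau equation was previously known for interaction exponents $\gamma>-2$. The Coulomb exponent is $\gamma=-3$.
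\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Landau equation}
Let $f(t,x,v)\ge0$ be a particle density on $\RR^3\times\RR^3$. We consider the Landau equation
\begin{equation}\label{eq:L}
\partial_tf+v\cdot\nabla_xf=Q(f,f).
\end{equation}
The collision operator acts in the velocity variable by
\[
Q(g,h)=\nabla\cdot\bigl(A[g]\nabla h-b[g]h\bigr),\qquad A[g]=a*g,\qquad b[g]=\nabla\cdot A[g],
\]
where $a(w)=|w|^{\gamma+2}(I-|w|^{-2}w\otimes w)$. The exponent describing collisions in a plasma is the Coulomb exponent $\gamma=-3$, and all our results concern this case. Then
\[
b[g]=-2\frac{w}{|w|^3}*g,\qquad Q(g,h)=A[g]:\nabla^2h+8\pi gh.
\]
The operator $Q(g,g)$ conserves the moments $U[g]=\int(1,v,|v|^2)g\dd v$ and vanishes on Maxwellians. We write $M[g]$ for the Maxwellian with the same moments as $g$.

\subsection{Previous results}
Guo \cite{Guo} constructed global smooth solutions of \eqref{eq:L} near a Maxwellian on the torus, and Carrapatoso and Mischler \cite{CM} allowed polynomial tails. Local solutions for large data were constructed by Henderson, Snelson, and Tarfulea \cite{HST}. For the spatially homogeneous equation with Coulomb interaction, Guillen and Silvestre \cite{GS} proved global regularity by showing that the Fisher information decreases. Rates of convergence to equilibrium had been obtained by Carrapatoso, Desvillettes, and He \cite{CDH}.

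The study of small solutions in the whole space goes back to Illner and Shinbrot \cite{IS} for the Boltzmann equation; see \cite{Toscani,BGGL} for their large time behavior. For the Landau equation, Luk \cite{Luk} proved stability of vacuum when $-2<\gamma<0$. He also showed that the solution approaches a solution of the free transport equation, which in general is not Maxwellian. Chaturvedi treated $0\le\gamma\le1$ in \cite{Ch1} and the non-cutoff Boltzmann equation with moderately soft potentials in \cite{Ch2}.

In these works, dispersion makes the collision term integrable in time. The very soft range $\gamma\le-2$, which contains the Coulomb case, was left open in \cite{Luk}. We know of no global regularity theorem in this range for small data far from Maxwellians.

\subsection{Dispersion and resonant dynamics}
The role of the exponent $-2$ is seen in the variables
\begin{equation}\label{eq:change}
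y=x/t,\qquad z=x-tv,\qquad g(t,y,z)=f(t,ty,y-z/t).
\end{equation}
This is the kinetic pseudo-conformal transformation, used for the Vlasov--Poisson system in \cite{FOPW}. Since $a$ is homogeneous, \eqref{eq:L} becomes
\[
\partial_tg-t^{-2}z\cdot\nabla_yg=t^{-3-\gamma}Q(g,g),
\]
where $Q$ now acts in $z$. The right-hand side is integrable in time exactly when $\gamma>-2$. In the Coulomb case,
\begin{equation}\label{eq:g}
\cT g=Q(g,g),\qquad \cT:=\partial_t-t^{-2}z\cdot\nabla_y.
\end{equation}
Now the transport term is the integrable one. Dropping it leaves the \emph{resonant equation}
\begin{equation}\label{eq:res}
\partial_sg=Q(g,g),
\end{equation}
which is the homogeneous Landau equation in $z$, with $y$ as a parameter. We denote its flow by $S_s$.

Smallness does not make \eqref{eq:res} perturbative. Data of size $\epsilon$ undergo a change of relative size one by time $1/\epsilon$, and a direct energy estimate only gives the bound $e^{C\epsilon t}$. Moreover, the density tends to zero as $|y|\to\infty$. Thus, at every time, some rays are still far from equilibrium while others are already in a fluid regime.

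We take our plan from the work of Kawamoto, Lee, Yang, and You \cite{KLYY} on the Coulomb Hartree--Fock equation. They view the half-density as a function of the frequency with values in an auxiliary Hilbert space. The leading nonlinear term cannot be removed by a phase, so they keep it as a flow on that space. A quantity controlled by this flow at each frequency gives a uniform bound, and the higher norms are allowed to grow. Here $y$ is the frequency, the auxiliary space consists of functions of $z$, and the controlled quantity is the Fisher information $4\|\nabla_z\sqrt g\|_{L^2_z}^2$. The main difference is that the flow of \cite{KLYY} runs in the time $\log t$, whereas ours runs in the time $t$. This requires a new top-order estimate.

\subsection{Main results}
Let $m$ be a smooth function on $\RR^3$, and let $F\ge0$ be a smooth function on $\RR^6$, such that for all multi-indices $\alpha$
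\begin{equation}\label{eq:H}
\begin{gathered}
0<m\le1,\qquad m\in L^1,\qquad |\partial^\alpha m|\le C_\alpha m,\\
|\partial^\alpha F(x,v)|\le C_\alpha m(v)e^{-|x|^2},\qquad \int F(x,v)\dd x\ge c_0m(v),
\end{gathered}
\end{equation}
where $c_0>0$. Put $f^\sharp(t,z,v)=f(t,z+tv,v)$. We call a smooth function $f\ge0$ \emph{regular} if, for every $\alpha$ and every $\lambda<1$, we have $|\partial_{z,v}^\alpha f^\sharp|\le Cm(v)e^{-\lambda|z|^2}$, locally uniformly in time.

\begin{theorem}\label{thm:main}
Let $\gamma=-3$ and assume \eqref{eq:H}. There exist $\epsilon_*,c,C>0$ such that, for $0<\epsilon\le\epsilon_*$, equation \eqref{eq:L} has a unique global regular solution with $f(0)=\epsilon F$. It satisfies
\begin{equation}\label{eq:decay}
f(t,x,v)\le C\epsilon\,m(v)e^{-c|x-tv|^2},\qquad \int f(t,x,v)\dd v\le C\epsilon\jp t^{-3}.
\end{equation}
Moreover, there are continuous functions $n,X,\theta$ on $\RR^3$, with $n\sim\epsilon m$, $|X|\le C$, and $\theta\sim1$, such that
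\[
f_\infty(z,y):=\frac{n(y)}{(2\pi\theta(y))^{3/2}}\exp\Bigl(-\frac{|z-X(y)|^2}{2\theta(y)}\Bigr)
\]
satisfies, for $t\ge1$,
\begin{equation}\label{eq:therm}
|f(t,x,v)-f_\infty(x-tv,x/t)|\le\frac{C\epsilon\,m(x/t)}{1+\epsilon\,m(x/t)\,t}\,e^{-c|x-tv|^2}.
\end{equation}
In particular, $f^\sharp(t)\to f_\infty$ in $L^1(\RR^6)$ as $t\to\infty$.
\end{theorem}

\begin{remark}
We make the following comments on Theorem~\ref{thm:main}.
\begin{enumerate}
\item By \eqref{eq:therm}, the density at $x=ty$ is asymptotic to $t^{-3}n(y)$, so the rate in \eqref{eq:decay} is sharp. The limiting distribution is a local Maxwellian in $v$ with temperature $t^{-2}\theta(x/t)$.
\item The scaling $f\mapsto\ell f(\ell t,\ell x,v)$ shows that any Gaussian may replace $e^{-|x|^2}$ in \eqref{eq:H}.
\item We do not treat all small nonnegative data. The lower bound on the velocity marginal in \eqref{eq:H} is used for ellipticity, and $\epsilon_*$ depends on $c_0$. In particular, Gaussian and compactly supported velocity tails are not covered.
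\end{enumerate}
\end{remark}

\begin{remark}[Confined initial data]
Let $\rho_0\in C_c^\infty(\RR^3)$ be nonnegative and nonzero. Then $F=\rho_0(x)m(v)$ satisfies \eqref{eq:H} for $m=e^{-\jp v}$ and for $m=\jp v^{-p}$ with $p>3$. The latter are the kappa distributions of plasma physics. These data describe a gas released from a container into vacuum.
\end{remark}

The next theorem shows that the resonant flow describes the solution uniformly in time, and that free transport does not.

\begin{theorem}[Failure of the collisionless approximation]\label{thm:free}
Let $f$ be the solution in Theorem~\ref{thm:main}, and define $g$ by \eqref{eq:change}. For every $\eta>0$ there are $t_1,\epsilon_1>0$ such that
\begin{equation}\label{eq:approx}
\|\epsilon^{-1}g(t,y,\cdot)-S_{\epsilon t}F(\cdot,y)\|_{L^2}\le\eta\,m(y)
\end{equation}
for all $\epsilon\le\epsilon_1$, $t\ge t_1$, and $y\in\RR^3$. Moreover,
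\begin{equation}\label{eq:gap}
\lim_{\epsilon\to0}\lim_{t\to\infty}\epsilon^{-1}\|f^\sharp(t)-\epsilon F\|_{L^1(\RR^6)}=\int\|F(\cdot,v)-M[F(\cdot,v)]\|_{L^1}\dd v.
\end{equation}
The right-hand side is positive unless $F(\cdot,v)$ is an isotropic Gaussian for every $v$.
\end{theorem}

\subsection{Fiber formulation}
We normalize each fiber by its size and measure time by its collision rate. Set
\[
\mu=\epsilon m(y),\qquad \sigma=1+\mu t,\qquad G=g/\mu,\qquad \Gin=F(\cdot,y)/m(y),
\]
and $\|h\|_*=\|\jp z^4h\|_{L^2_z}$. Both theorems follow from the next one.

\begin{theorem}\label{thm:fiber}
Assume \eqref{eq:H}. For every sufficiently large $t_0$ there is $\epsilon(t_0)>0$ such that, for $\epsilon\le\epsilon(t_0)$, the regular solution is global. For $t\ge t_0$ and $y\in\RR^3$, it satisfies
\begin{gather}
G\le Ce^{-c|z|^2},\qquad |G-M[G]|\le C\sigma^{-1}e^{-c|z|^2},\label{eq:f1}\\
|\partial_tU[G]|\le Ct^{-2},\qquad |U[G]-U[\Gin]|\le Ct_0^{-1},\label{eq:f2}\\
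\|G-S_{\mu t}\Gin\|_*\le Ce^{C\sigma}t_0^{-1}.\label{eq:f3}
\end{gather}
The constants $c,C$ are independent of $t_0$ and $\epsilon$.
\end{theorem}

\subsection{Strategy of proof}
We split $G=M+R$ with $M=M[G]$, as in Liu, Yang, and Yu \cite{LYY}. Derivatives of order at most $11$ are estimated for each fixed $y$, with the transport term as a source. This loses one derivative but gains $t^{-2}$. The derivatives of order $12$ may therefore grow like $t^{3/4}$. For bounded $\sigma$, the function $R$ is not small, and we compare $G$ with the exact resonant solution. For large $\sigma$, we use the coercivity of the linearized operator.

At order $12$, the transport term must be integrated by parts, so the energy must be given by a multiplicative weight. The weight $1/M$ symmetrizes the linearized operator. However, $G$ need not decay as fast as $\sqrt M$, and transport acting on this weight produces $|z|^3$. We use instead
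\[
\iint\frac{|\partial^\alpha g/\mu|^2}{\omega+\Theta M}\dd z\dd y,\qquad \Theta\sim\sigma^{5/4},
\]
where $\omega$ is a wide Gaussian. The denominator acts as a regularization of $\Theta G$. The energy is thus modeled on the derivative $\partial g/(2\sqrt g)$ of the half-density. With this weight, the linearized operator is dissipative up to an error $\Theta^{-1}$, which is integrable in $\sigma$. The cost is a factor $\Theta^{1/2}\lesssim t^{5/8}$, which is within the permitted growth.

The separate treatment of a Maxwellian core and a slower tail goes back to Caflisch \cite{Caflisch}; see also \cite{GMM,CM}. We also use time-dependent Gaussian weights as in \cite{HST,Luk}, Gaussian barriers as in \cite{CSS}, and a version of Alinhac's ghost weight \cite{Alinhac}.

\subsection{Notation}
For $\xi\in\RR^3$, set
\[
|\xi|_z^2=\jp z^{-3}\bigl(|\xi|^2+|z\times\xi|^2\bigr).
\]
Thus $\jp z^{-3/2}|\xi|\le|\xi|_z\le\jp z^{-1/2}|\xi|$ and $|z|_z\le\jp z^{-1/2}$. For a positive weight $W(z)$, define
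\begin{gather*}
\|h\|_W^2=\int\frac{h^2}W\dd z,\qquad [h]_W^2=\int\frac{|\nabla h|_z^2+\jp z^{-1}h^2}W\dd z,\\
\cD_W(\phi)=\int\bigl(|\nabla\phi|_z^2+\jp z^{-1}\phi^2\bigr)W\dd z.
\end{gather*}
We write $\Gamma(g,h)=Q(g,h)+Q(h,g)$. The \emph{collision invariants} are the linear combinations of $1,z_1,z_2,z_3,|z|^2$. By polarization, $\Gamma(g,h)$ is orthogonal to them in $L^2$. Uniformly local Sobolev spaces are denoted by $H^n_{\mathrm{ul}}$.

\subsection{Organization of the paper}
Section~\ref{sec:pre} contains the estimates for $Q$ and the local theory. Section~\ref{sec:res} treats the resonant equation and its linearization. The estimates at fixed $y$ are in Section~\ref{sec:decay}, and the top-order estimate is in Section~\ref{sec:energy}. The theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Some lemmas}
Fix a compact set $\cK$ of moment vectors of Maxwellians, and a constant $C_*$ that bounds $\|M\|_*$ for all Maxwellians with $U[M]\in\cK$. We call $g(z)$ \emph{nondegenerate} if $g\ge0$, $U[g]\in\cK$, and $\|g\|_*\le C_*$. Constants in this subsection may depend on $\cK$ and $C_*$. Estimates of the following type are classical; see \cite{Guo,HST}.

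\begin{lemma}\label{lem:coef}
For every $g$,
\begin{equation}\label{eq:Aup}
|A[g]\xi\cdot\xi'|\lesssim\|g\|_*|\xi|_z|\xi'|_z,
\end{equation}
and $b[g]=b'+b''$ with $\|\jp z^2b'\|_{L^\infty}+\|\jp z^4b''\|_{L^6}\lesssim\|g\|_*$. If $g$ is nondegenerate, then $A[g]\xi\cdot\xi\gtrsim|\xi|_z^2$. In that case there is also $\Lambda_0>0$, depending only on $\cK$ and $C_*$, such that
\begin{equation}\label{eq:super}
A[g]:\nabla^2e^{-\lambda|z|^2}\le-c\lambda\jp z^{-1}e^{-\lambda|z|^2},\qquad 0<\lambda\le\Lambda_0.
\end{equation}
\end{lemma}

\begin{proof}
We have $a(z-z_*)\xi\cdot\xi=|z-z_*|^{-3}|(z-z_*)\times\xi|^2$. Where $|z-z_*|\ge\jp z/2$, this is $\lesssim\jp{z_*}^2|\xi|_z^2$. Elsewhere $\jp{z_*}\gtrsim\jp z$, and it is $\lesssim|z-z_*|^{-1}\jp{z_*}^3|\xi|_z^2$. Integrating against $|g(z_*)|$ and using Cauchy--Schwarz and $a\ge0$, we obtain \eqref{eq:Aup}. The same splitting defines $b'$ and $b''$. The bound for $b''$ follows from $|b''|\lesssim\jp z^{-4}\,|\cdot|^{-2}*(\jp\cdot^4|g|)$ and the Hardy--Littlewood--Sobolev inequality.

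If $g$ is nondegenerate, a fixed ball $B$ contains half of its mass. By the $L^2$ bound, the intersection of $B$ with any sufficiently thin tube contains at most a quarter of the mass. Since $|(z-z_*)\times\xi|/|\xi|$ is the distance from $z_*$ to a line, the integral $\int_B|(z-z_*)\times\xi|^2g(z_*)\dd z_*$ is at least $c|\xi|^2$. It is also at least $c|z\times\xi|^2-C|\xi|^2$. As $|z-z_*|\lesssim\jp z$ on $B$, the lower bound follows. It gives $\operatorname{tr}A[g]\gtrsim\jp z^{-1}$, while $A[g]z\cdot z\lesssim\jp z^{-1}$ by \eqref{eq:Aup}. This proves \eqref{eq:super}.
\end{proof}

Fix $0<\Lambda\le\min(\Lambda_0/2,1/4)$ so small that $M\lesssim e^{-2\Lambda|z|^2}$ whenever $U[M]\in\cK$. From now on, $M$ denotes such a Maxwellian, and
\[
\lambda_1=\Lambda/10,\qquad \omega=e^{-\lambda|z|^2}\quad\text{with }\lambda_1\le\lambda\le2\lambda_1.
\]
In particular, $\jp z^jM\lesssim_j\omega$ for every $j$. The weights $\jp z^{-8}$, $M$, and $\omega+\Theta M$ with $\Theta\ge0$ are called \emph{admissible}. Uniformly in $\Theta$, they satisfy
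\begin{equation}\label{eq:adm}
|\nabla W|_z\lesssim\jp z^{-1/2}W,\qquad |A[g]:\nabla^2W|\lesssim\|g\|_*W.
\end{equation}
Indeed, both bounds are additive in $W$, and for each summand they follow from $|z|_z\le\jp z^{-1/2}$ and \eqref{eq:Aup}. Consequently,
\begin{equation}\label{eq:equiv}
[h]_W^2\sim\cD_W(h/W),\qquad \|\jp z^{-3/2}W^{-1/2}h\|_{H^1}\lesssim[h]_W.
\end{equation}

\begin{lemma}\label{lem:tri}
Let $W$ be admissible. Then
\begin{equation}\label{eq:tri}
\Bigl|\int\phi\,Q(g,h)\Bigr|\lesssim\|g\|_*[h]_W\cD_W(\phi)^{1/2}.
\end{equation}
If $g$ is nondegenerate, then
\begin{equation}\label{eq:crude}
\int\frac hW\,Q(g,h)\le-c[h]_W^2+C\|h\|_W^2.
\end{equation}
\end{lemma}

\begin{proof}
Integrate by parts once in \eqref{eq:tri}. The term with $A[g]$ is controlled by \eqref{eq:Aup}. For the other term, use $|\nabla\phi|\le\jp z^{3/2}|\nabla\phi|_z$ and
\[
\|\jp z^{3/2}b[g]W^{-1/2}h\|_{L^2}\lesssim\|g\|_*\|\jp z^{-1/2}h\|_W+\|\jp z^3b''\|_{L^6}\|\jp z^{-3/2}W^{-1/2}h\|_{L^3}.
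\]
The right-hand side is $\lesssim\|g\|_*[h]_W$ by \eqref{eq:equiv}.

Next, two integrations by parts give
\begin{equation}\label{eq:id}
\int\phi\,Q(g,W\phi)=-\int WA[g]\nabla\phi\cdot\nabla\phi+\frac12\int\phi^2\bigl(A[g]:\nabla^2W+8\pi gW\bigr).
\end{equation}
Take $\phi=h/W$. By \eqref{eq:equiv} and the Gagliardo--Nirenberg inequality,
\[
\int\frac{gh^2}W\le\|g\|_*\|\jp z^{-3/2}W^{-1/2}h\|_{L^4}^2\lesssim\|h\|_W^{1/2}[h]_W^{3/2}.
\]
Now \eqref{eq:crude} follows from Lemma~\ref{lem:coef}, \eqref{eq:adm}, and Young's inequality.
\end{proof}

\subsection{Local well-posedness}
Set
\[
N_{n,\lambda}(f(t))=\|m(v)^{-1}e^{\lambda|z|^2}f^\sharp(t)\|_{H^n_{\mathrm{ul}}(\RR^6)}.
\]
The proof of the following lemma is the energy method of \cite{HST}, with weights adapted to \eqref{eq:H}.

\begin{lemma}\label{lem:LWP}
There is a unique maximal regular solution with $f(0)=\epsilon F$, defined on an interval $[0,T_*)$. If $T_*<\infty$, then $N_{12,\lambda}(f(t))$ is unbounded on $[0,T_*)$ for every $\lambda>0$. For every $T>0$ and all $\epsilon$ small enough in terms of $T$, we have $T_*>T$ and
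\begin{equation}\label{eq:short}
|\partial^\alpha(f^\sharp(t)-\epsilon F)|\le C_T\epsilon^2m(v)e^{-3|z|^2/4},\qquad |\alpha|\le12,\quad 0\le t\le T.
\end{equation}
\end{lemma}

\begin{proof}
We work on a bounded time interval, on which constants may depend. Given $k\ge0$, consider the linear equation $\partial_th+v\cdot\nabla_xh=Q(k,h)$. With $D=\nabla_v-t\nabla_z$, it reads
\[
\partial_th^\sharp=A:D^2h^\sharp+8\pi k^\sharp h^\sharp,\qquad A=\int a(w)k^\sharp(t,z+tw,v-w)\dd w\ge0.
\]
Fix $\lambda_*>0$ and put $\mathsf k_n=N_{n,\lambda_*}(k(t))$. Splitting the integral at $|tw|=|z|/2$ and using $m\in L^1\cap L^\infty$, we find
\[
\int|w|^{-1}m(v-w)e^{-\lambda_*|z+tw|^2/2}\dd w\lesssim\jp z^{-1}.
\]
Minkowski's inequality on unit cubes therefore gives $\|\jp zA\|_{H^n_{\mathrm{ul}}}\lesssim\mathsf k_n$.

Let $\lambda(t)\in(0,1)$ be smooth with $\lambda'<0$, and set $u=m(v)^{-1}e^{\lambda(t)|z|^2}h^\sharp$. Then
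\[
\partial_tu=A:D^2u+B\cdot Du+\jp zEu-|\lambda'||z|^2u,\qquad \|(A,B,E)\|_{H^n_{\mathrm{ul}}}\lesssim\mathsf k_n.
\]
Apply $\partial^\alpha$, $|\alpha|\le n$, and test with $\chi\partial^\alpha u$, where $\chi$ is a translate of $e^{-\jp{(z,v)}}$. The principal term is nonpositive up to $C\|A\|_{C^2}\int\chi|\partial^\alpha u|^2$. The terms with exactly one derivative on $A$ have the form
\[
\int\chi\,(\partial_jA:D^2u')\,\partial_ju',\qquad u'=\partial^{\alpha-e_j}u.
\]
Since $A$ is symmetric, two integrations by parts bound them by $C\|A\|_{C^2}\int\chi|\nabla u'|^2$. The term $B\cdot D\partial^\alpha u$ needs one integration by parts. All terms containing a factor $\jp z$ are handled by Young's inequality and the damping $|\lambda'||z|^2$. In the remaining products we use $H^4_{\mathrm{ul}}\subset L^\infty$. For $n\ge12$ and $n'=\max(12,n-1)$, we obtain
\begin{equation}\label{eq:lin}
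\|u(t)\|_{H^n_{\mathrm{ul}}}^2\lesssim\|u(t_1)\|_{H^n_{\mathrm{ul}}}^2+\int_{t_1}^t\Bigl((1+\mathsf k_{n'}^2)\|u\|_{H^n_{\mathrm{ul}}}^2+\mathsf k_n^2\|u\|_{H^{n'}_{\mathrm{ul}}}^2\Bigr)\dd t'.
\end{equation}

The linear equation is solved by vanishing viscosity, and it preserves nonnegativity. By \eqref{eq:lin}, the iterates of $k\mapsto h$ are bounded in $N_{12,\lambda(t)}$ on a time interval depending only on the norm of the data. The difference of two iterates solves the same equation with a source. After division by the weight, this source is bounded in $L^2$ on unit cubes by $C\jp zN_{0,\lambda(t)}(k_1-k_2)$. The estimate without derivatives then gives a contraction, and also uniqueness.

Now take $k=h=f$. If some $N_{12,\lambda_*}(f)$ stays bounded, then \eqref{eq:lin} bounds $N_{12,\lambda}(f)$ for all $\lambda<1$, and then all $N_{n,\lambda}(f)$ by induction on $n$. This proves regularity and the continuation criterion. Finally, for small $\epsilon$, \eqref{eq:lin} and a continuity argument give $N_{18,7/8}(f)\le C_T\epsilon$ on $[0,T]$. Inserting this in the equation for $\partial_tf^\sharp$ proves \eqref{eq:short}.
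\end{proof}

\section{Resonant equation}\label{sec:res}

\subsection{Relaxation}
We use two results on \eqref{eq:res} with $\gamma=-3$.
\begin{enumerate}
\item[(GS)] If $h\ge0$ is bounded by a Maxwellian, then \eqref{eq:res} has a global smooth solution $S_sh$. It belongs to the Schwartz class for $s>0$, and its Fisher information $I(S_sh)=4\|\nabla\sqrt{S_sh}\|_{L^2}^2$ is nonincreasing \cite{GS}.
\item[(CDH)] Let $h$ have the moments of the standard Maxwellian $M$, finite entropy, and a finite moment of order $\ell>19/2$. Then the relative entropy of $S_sh$ with respect to $M$ is at most $C(1+s)^{-\beta}$ for each $\beta<(2\ell-19)/9$. The constant depends only on $\beta$, $\ell$, and the initial entropy and moment \cite[Theorem~2]{CDH}.
\end{enumerate}
When all derivatives of $h$ have Gaussian decay, as they do below, the solution is smooth and rapidly decaying up to $s=0$ by the local theory \cite{HST}.

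\begin{lemma}\label{lem:relax}
There is $C_H$ such that, for all $y\in\RR^3$ and $s\ge0$,
\[
\|S_s\Gin-M[\Gin]\|_*\le C_H(1+s)^{-1}.
\]
Moreover, $\|S_s\Gin-\Gin\|_*\lesssim s^{1/2}$ for $0\le s\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:H}, we have $|\partial_z^\alpha\Gin|\le C_\alpha e^{-|z|^2}$ and $\int\Gin\ge c_0$. Hence the mass and temperature of $\Gin$ are bounded above and below, and its mean is bounded, uniformly in $y$. For $h\ge0$, Taylor's formula gives $|\nabla h(z)|^2\lesssim h(z)\sup_{B(z,1)}(h+|\nabla^2h|)$. Thus $I(\Gin)\lesssim1$.

Put $\bar G=S_s\Gin$. By (GS) and Sobolev's inequality, $\|\bar G\|_{L^3}\lesssim1$, so $|\cdot|^{-1}*\bar G$ is bounded. The symmetrized weak formulation of \eqref{eq:res} gives, for $\ell\ge2$,
\[
\frac{\mathrm d}{\mathrm ds}\int\jp z^\ell\bar G\lesssim\iint\frac{\jp z^{\ell-2}}{|z-z_*|}\bar G(z)\bar G(z_*)\dd z\dd z_*\lesssim\int\jp z^{\ell-2}\bar G.
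\]
Therefore the moment of order $32$ grows at most polynomially. Let $\bar R=\bar G-M[\Gin]$. After a rescaling with parameters in a compact set, (CDH) and the Csisz\'ar--Kullback inequality show that $\|\bar R\|_{L^1}$ decays faster than any power of $s$. The first claim follows from H\"older's inequality in the form
\[
\|\bar R\|_*^2\le\|\bar R\|_{L^1}^{1/4}\|\jp z^{32}\bar R\|_{L^1}^{1/4}\|\bar R\|_{L^3}^{3/2}.
\]
The difference $h=\bar G-\Gin$ solves $\partial_sh=Q(\bar G,h)+Q(\bar G,\Gin)$. Lemma~\ref{lem:tri} with $W=\jp z^{-8}$ gives $\partial_s\|h\|_*^2\lesssim\|h\|_*^2+1$, which proves the second claim.
\end{proof}

We now fix $\cK$ to be a compact neighborhood of the closure of $\{U[\Gin]:y\in\RR^3\}$, and we set $C_*=\sup_\cK\|M\|_*+2C_H$. This fixes $\Lambda$ and $\lambda_1$. From here on, implicit constants depend only on $m$ and $F$.

\subsection{The linearized operator}
Let $\Pi$ be the orthogonal projection in $L^2(M\dd z)$ onto the collision invariants, and write $|\Pi\phi|$ for the norm of $\Pi\phi$ in this space. We use the coercivity estimate of Guo \cite[Lemma~5 and Corollary~1]{Guo}:
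\begin{equation}\label{eq:Guo}
\int\phi\,\Gamma(M,M\phi)\le-c\,\cD_M(\phi-\Pi\phi).
\end{equation}
It is stated there for one Maxwellian. By translation and scaling, it holds uniformly for $U[M]\in\cK$.

\begin{lemma}\label{lem:two}
There is $\Theta_0\ge1$ with the following property. Let $\Theta\ge\Theta_0$, $W=\omega+\Theta M$, $h=W\phi$, and $\psi=\phi-\Pi\phi$. Then, uniformly in $\Theta$,
\begin{equation}\label{eq:two}
\int\phi\,\Gamma(M,h)\le-c\,\cD_W(\psi)+C\Theta^{-1}\|h\|_W^2,
\end{equation}
\begin{equation}\label{eq:macro}
\cD_W(\psi)\lesssim[h]_W^2+\|h\|_W^2,\qquad [h]_W^2\lesssim\cD_W(\psi)+\|h\|_W^2.
\end{equation}
If $h$ is orthogonal in $L^2$ to the collision invariants, then $\int\phi\,\Gamma(M,h)\le-c[h]_W^2$.
\end{lemma}

\begin{proof}
We have $\Theta|\Pi\phi|^2\le\|h\|_W^2$ and $\cD_W(\Pi\phi)\lesssim\Theta|\Pi\phi|^2$. Together with \eqref{eq:equiv}, this gives \eqref{eq:macro}. By linearity,
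\[
\int\phi\,\Gamma(M,h)=\Theta\int\phi\,\Gamma(M,M\phi)+\int\phi\,Q(M,\omega\phi)+\int\phi\,Q(\omega\phi,M).
\]
The first term is at most $-c\Theta\cD_M(\psi)$. By \eqref{eq:id} and \eqref{eq:super}, the second is at most $-c\cD_\omega(\phi)+C\cD_M(\phi)$. By \eqref{eq:tri} with the weight $M$, the third is bounded by
\[
C\|\omega\phi\|_*\cD_M(\phi)^{1/2}\lesssim\cD_\omega(\phi)^{1/2}\cD_M(\phi)^{1/2}.
\]
Also $\cD_M(\phi)\lesssim\cD_M(\psi)+|\Pi\phi|^2$ and $\cD_\omega(\psi)\lesssim\cD_\omega(\phi)+|\Pi\phi|^2$. Since $\cD_W=\cD_\omega+\Theta\cD_M$, for large $\Theta$ we obtain
\begin{equation}\label{eq:two2}
\int\phi\,\Gamma(M,h)\le-c\,\cD_W(\psi)+C|\Pi\phi|^2.
\end{equation}
This implies \eqref{eq:two}.

In the orthogonal case, $\Theta\int M\phi e=-\int\omega\phi e$ for every collision invariant $e$. Hence $\Theta^2|\Pi\phi|^2\lesssim\cD_W(\phi)$, and so $\cD_W(\phi)\le2\cD_W(\psi)+C\Theta^{-1}\cD_W(\phi)$. For large $\Theta$, the last claim follows from \eqref{eq:two2}.
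\end{proof}

The next proposition does not require $G$ to be close to equilibrium.

\begin{proposition}\label{prop:lin}
Let $G$ be nondegenerate, $M=M[G]$, and $R=G-M$. With the notation of Lemma~\ref{lem:two},
\begin{equation}\label{eq:P1}
\int\phi\,\Gamma(G,h)\le-c\,\cD_W(\psi)+C\bigl(\Theta^{-1}+\Theta[R]_\omega^2\bigr)\|h\|_W^2.
\end{equation}
If $\Theta=\Theta_0$ and $h$ is orthogonal to the collision invariants, then
\begin{equation}\label{eq:P2}
\int\phi\,\Gamma(G,h)\le-c[h]_W^2+C[R]_\omega^2\|h\|_W^2.
\end{equation}
Finally, there is a constant $\eta_0>0$ such that, for $\Theta=\Theta_0$,
\begin{equation}\label{eq:P3}
\int\frac RW\,Q(G,G)\le-c[R]_W^2+C\mathbf 1_{\{\|R\|_*>\eta_0\}}\|R\|_W^2.
\end{equation}
\end{proposition}

\begin{proof}
We use $\|h\|_*^2\lesssim\Theta\|h\|_W^2$, $[R]_W\le[R]_\omega$, and $\|R\|_*\lesssim[R]_\omega$.

Suppose first that $\|R\|_*\le\eta_0$, where $\eta_0$ is small. Since $\Gamma(R,h)$ is orthogonal to the collision invariants, \eqref{eq:tri} gives
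\[
\Bigl|\int\phi\,\Gamma(R,h)\Bigr|=\Bigl|\int\psi\,\Gamma(R,h)\Bigr|\lesssim\cD_W(\psi)^{1/2}\bigl(\|R\|_*[h]_W+\Theta^{1/2}[R]_\omega\|h\|_W\bigr).
\]
Adding \eqref{eq:two} and using \eqref{eq:macro} proves \eqref{eq:P1}. The same bound holds with $[h]_W$ in place of $\cD_W(\psi)^{1/2}$, by applying \eqref{eq:tri} to $\phi$. With the last claim of Lemma~\ref{lem:two}, this proves \eqref{eq:P2}. That claim also gives \eqref{eq:P3}, because $Q(G,G)=\Gamma(M,R)+Q(R,R)$ and $|\int RQ(R,R)/W|\lesssim\eta_0[R]_W^2$.

Suppose next that $\|R\|_*>\eta_0$. Then $1+[G]_W\lesssim[R]_\omega$. Applying \eqref{eq:crude} to $Q(G,h)$ and \eqref{eq:tri} to $Q(h,G)$, we get
\[
\int\phi\,\Gamma(G,h)\le-c[h]_W^2+C\Theta[R]_\omega^2\|h\|_W^2.
\]
This proves \eqref{eq:P2} and, with \eqref{eq:macro}, also \eqref{eq:P1}. The same two estimates applied to $Q(G,G)=Q(G,R)+Q(R,M)$ give \eqref{eq:P3}.
\end{proof}

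\section{Error and decay estimates}\label{sec:decay}

\subsection{The bootstrap}
Let $t_0\ge2$. Choose $\epsilon(t_0)$ so that Lemma~\ref{lem:LWP} applies with $T=t_0$, and so that $\epsilon t_0^3\le1$ and $C_{t_0}\epsilon\le t_0^{-1}$ for $\epsilon\le\epsilon(t_0)$. Implicit constants will not depend on $t_0$, $\epsilon$, $y$, or the length of the time interval. From now on,
\[
\omega=e^{-\lambda_1(1+t^{-1/4})|z|^2},\qquad\text{so that}\qquad \partial_t\omega=\tfrac14\lambda_1t^{-5/4}|z|^2\omega.
\]
Let $M=M[G]$ and $R=G-M$. For a multi-index $\alpha$ in $(y,z)$, put
\[
G_\alpha=\mu^{-1}\partial^\alpha g,\qquad M_\alpha=\mu^{-1}\partial^\alpha(\mu M),\qquad R_\alpha=G_\alpha-M_\alpha.
\]
The span of the collision invariants is preserved by $\nabla_z$. Hence every $R_\alpha$ is orthogonal to them. Since $g(t,y,z)=f^\sharp(t,z,y-z/t)$ and $m(y-z/t)\le m(y)e^{C|z|}$, \eqref{eq:short} gives
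\begin{equation}\label{eq:init}
|G_\alpha(t_0)|\lesssim e^{-|z|^2/2}\quad(|\alpha|\le12),\qquad |G(t_0)-\Gin|\lesssim t_0^{-1}e^{-|z|^2/2}.
\end{equation}
For $t_0\le T<T_*$, define
\begin{align*}
\mathcal B_1(T)&=\sup_{t_0\le t\le T}\sup_y\sigma\|R\|_*,\\
\mathcal B_2(T)&=\sup_{t_0\le t\le T}\sup_{y_0}t^{-3/4}\Bigl(\sum_{|\alpha|\le12}\int_{B(y_0,1)}\|G_\alpha\|_\omega^2\dd y\Bigr)^{1/2}.
\end{align*}

\begin{proposition}\label{prop:boot}
Let $t_0$ be sufficiently large and $\epsilon\le\epsilon(t_0)$. If
\begin{equation}\label{eq:boot}
\mathcal B_1(T)\le2C_H,\qquad \mathcal B_2(T)\le1,
\end{equation}
then $\mathcal B_1(T)\le\frac32C_H$ and $\mathcal B_2(T)\le\frac12$.
\end{proposition}

The proof is completed in Section~\ref{sec:energy}. Until then, we assume \eqref{eq:boot} and $t_0\le t\le T$.

\subsection{The remainder}
Sobolev embedding in $y$ gives
\begin{equation}\label{eq:sup}
\sup_y\|G_\alpha\|_\omega\lesssim t^{3/4},\qquad |\alpha|\le10.
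\end{equation}
For $0\le n\le11$, define
\[
\sa_n(y)^2=1+\sum_{|\alpha|\le n+1}\int_{t_0}^Tt^{-11/4}\|G_\alpha(t,y)\|_\omega^2\dd t.
\]
By \eqref{eq:boot} and \eqref{eq:sup},
\begin{equation}\label{eq:a}
\sup_y\sa_9\lesssim1,\qquad \sup_{y_0}\int_{B(y_0,1)}\sa_{11}^2\dd y\lesssim1.
\end{equation}
If $n_1+\dots+n_j\le12$, at most one $n_i$ exceeds $6$. Therefore
\begin{equation}\label{eq:prod}
\sa_{n_1}\cdots\sa_{n_j}\lesssim\sa_{\max n_i}.
\end{equation}

Since $Q(M,M)=0$, equation \eqref{eq:g} gives
\begin{equation}\label{eq:R}
\partial_tR_\alpha=\mu\sum_{\beta\le\alpha}\binom\alpha\beta\Bigl(\Gamma(M_\beta,R_{\alpha-\beta})+\tfrac12\Gamma(R_\beta,R_{\alpha-\beta})\Bigr)+\cE_\alpha,
\end{equation}
where the remainder is
\[
\cE_\alpha=t^{-2}\mu^{-1}\partial^\alpha(z\cdot\nabla_yg)-\partial_tM_\alpha.
\]

\begin{lemma}\label{lem:error}
If $t_0$ is large, then $G$ is nondegenerate for all $t$ and $y$, and $|\partial_tM|\lesssim t^{-5/4}\omega$. For $|\alpha|=n\le11$,
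\[
|M_\alpha|+|\nabla_zM_\alpha|\lesssim\sa_n\jp z^{2n+1}M,\qquad \int_{t_0}^Tt^{5/4}\|\jp z^{-1}\cE_\alpha\|_\omega^2\dd t\lesssim\sa_n^2.
\]
\end{lemma}

\begin{proof}
For a multi-index $\beta$ in $y$, let $U_\beta=U[G_\beta]$. Collisions conserve the moments, so
\begin{equation}\label{eq:U}
|\partial_tU_\beta|\lesssim t^{-2}\sum_{|\alpha|\le|\beta|+1}\|G_\alpha\|_\omega.
\end{equation}
By \eqref{eq:init} and \eqref{eq:sup}, we have $|\partial_tU[G]|\lesssim t^{-5/4}$ and $|U[G]-U[\Gin]|\lesssim t_0^{-1/4}$. Thus $U[G]\in\cK$ for large $t_0$, and $\|G\|_*\le C_*$ by \eqref{eq:boot}. The bound for $\partial_tM$ follows as well. By \eqref{eq:U} and Cauchy--Schwarz in $t$, we also have $|U_\beta|\lesssim\sa_{|\beta|}$.

The Maxwellian is a smooth function of its moments, homogeneous of degree one. Hence $M_\alpha$ is a finite sum of terms
\[
p(U[G],z)\,M\,U_{\beta_1}\cdots U_{\beta_j},\qquad |\beta_1|+\dots+|\beta_j|\le n.
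\]
Here we multiply components of the $U_{\beta_i}$, and $p$ is a polynomial in $z$ of degree at most $2n$ with smooth coefficients. The first estimate follows from \eqref{eq:prod}. In $\partial_tM_\alpha$, one factor is replaced by some $\partial_tU_\beta$, possibly with $\beta=0$, and $\int t^{5/4}|\partial_tU_\beta|^2\dd t\lesssim\sa_{|\beta|}^2$. Thus \eqref{eq:prod} controls its contribution to $\cE_\alpha$. The other part of $\cE_\alpha$ is bounded by $Ct^{-2}\jp z\sum_{|\beta|\le n+1}|G_\beta|$, and we use the definition of $\sa_n$.
\end{proof}

\subsection{Bounds on each fiber}
Put $K=\max(2,2C_H/\eta_0)$. By \eqref{eq:boot}, $\|R\|_*\le\eta_0$ whenever $\sigma\ge K$.

\begin{lemma}\label{lem:fiber}
For $|\alpha|=n\le11$ and every $y$,
\begin{equation}\label{eq:fiber}
\sup_t\|G_\alpha\|_\omega^2+\sup_t\|R_\alpha\|_\omega^2+\int_{t_0}^T\mu[R_\alpha]_\omega^2\dd t\lesssim\sa_n^2.
\end{equation}
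Consequently, \eqref{eq:f2} holds, and $|G_\alpha|\lesssim e^{-\lambda_1|z|^2/4}$ for $|\alpha|\le7$.
\end{lemma}

\begin{proof}
Fix $y$ and let $W=\omega+\Theta_0M\sim\omega$. By Lemma~\ref{lem:error},
\[
-\int R_\alpha^2\frac{\partial_tW}{W^2}+2\int\frac{R_\alpha\cE_\alpha}W\lesssim t^{-5/4}\|R_\alpha\|_W^2+t^{5/4}\|\jp z^{-1}\cE_\alpha\|_\omega^2.
\]
Here the term $-ct^{-5/4}\||z|R_\alpha\|_\omega^2$ coming from $\partial_t\omega$ has absorbed one power of $z$ in the remainder.

For $\alpha=0$, the collision term in \eqref{eq:R} is $\mu Q(G,G)$. By \eqref{eq:P3},
\[
\partial_t\|R\|_W^2+c\mu[R]_W^2\lesssim\bigl(\mu\mathbf 1_{\{\sigma\le K\}}+t^{-5/4}\bigr)\|R\|_W^2+t^{5/4}\|\jp z^{-1}\cE_0\|_\omega^2.
\]
Since $\int\mu\mathbf 1_{\{\sigma\le K\}}\dd t\le K$, Gr\"onwall's inequality proves \eqref{eq:fiber} for $n=0$.

Let $n\ge1$, and assume \eqref{eq:fiber} at lower orders. The terms of \eqref{eq:R} containing $R_\alpha$ add up to $\mu\Gamma(G,R_\alpha)$, to which we apply \eqref{eq:P2}. For the others we use \eqref{eq:tri}. We have $\|M_\beta\|_*+[M_\beta]_\omega\lesssim\sa_{|\beta|}$ and $\|R_\beta\|_*\lesssim[R_\beta]_\omega$, and also $\|R_\beta\|_*\lesssim\sa_{|\beta|}$ when $|\beta|<n$. Young's inequality gives
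\begin{align*}
\partial_t\|R_\alpha\|_W^2+c\mu[R_\alpha]_W^2\lesssim{}&\bigl(\mu[R]_\omega^2+t^{-5/4}\bigr)\|R_\alpha\|_W^2\\
&+\mu\sum_{0\ne\beta\le\alpha}\sa_{|\beta|}^2[R_{\alpha-\beta}]_\omega^2+t^{5/4}\|\jp z^{-1}\cE_\alpha\|_\omega^2.
\end{align*}
The first coefficient has a bounded time integral by the case $n=0$. The second line has time integral $\lesssim\sa_n^2$, by the induction hypothesis, \eqref{eq:prod}, and Lemma~\ref{lem:error}. This proves \eqref{eq:fiber}.

By \eqref{eq:a}, the norms $\|G_\alpha\|_\omega$ are bounded for $|\alpha|\le9$. The last assertions follow from \eqref{eq:U}, \eqref{eq:init}, and Sobolev embedding on unit balls in $z$.
\end{proof}

\begin{lemma}\label{lem:gauss}
We have $G\lesssim e^{-\Lambda|z|^2}$, and $|G_\alpha|+|R_\alpha|\lesssim e^{-2\lambda_1|z|^2}$ for $|\alpha|\le4$.
\end{lemma}

\begin{proof}
Let $\Phi=C_1\mu e^{-\Lambda(1+t^{-1/4})|z|^2}$. By \eqref{eq:super} and Lemma~\ref{lem:fiber}, there is a constant $r$ such that, for $|z|\ge r$,
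\begin{gather*}
\cT\Phi\ge\bigl(\tfrac14\Lambda t^{-5/4}|z|^2-Ct^{-2}|z|\bigr)\Phi\ge0,\\
A[g]:\nabla_z^2\Phi+8\pi g\Phi\le\mu\bigl(-c\jp z^{-1}+8\pi G\bigr)\Phi\le0.
\end{gather*}
Thus $\Phi$ is a supersolution, in $|z|>r$, of the linear equation $\cT h=A[g]:\nabla_z^2h+8\pi gh$ solved by $g$. For large $C_1$, we have $g\le\Phi$ at $t=t_0$ and on $|z|\le r$. Both functions tend to zero as $|(y,z)|\to\infty$, uniformly on $[t_0,T]$, because $m$ is integrable and Lipschitz. The maximum principle gives $g\le\Phi$.

On the unit ball centered at $(y_0,z_0)$, the function $g/\mu(y_0)$ is bounded in $C^7$ and is $O(e^{-\Lambda|z_0|^2/2})$. By interpolation, its derivatives of order at most $4$ are $O(e^{-3\Lambda|z_0|^2/14})$. Since $3\Lambda/14>2\lambda_1$, this proves the bound for $G_\alpha$. The bound for $R_\alpha$ follows from Lemma~\ref{lem:error}.
\end{proof}

\subsection{Decay and comparison}

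\begin{lemma}\label{lem:decay}
We have
\[
\|R\|_\omega\lesssim\sigma^{-15/8},\qquad [R]_\omega\lesssim\sigma^{-5/4},\qquad |R|\lesssim\sigma^{-1}\omega^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $W=\omega+\Theta_0M$ and $Y=\|R\|_W^2$. By Lemma~\ref{lem:gauss} and \eqref{eq:f2}, we have $|\partial_tM|\lesssim t^{-2}\omega$, and for every $j$,
\[
\|\jp z^jR\|_\omega\lesssim_j1,\qquad \|\jp z^j\cE_0\|_\omega\lesssim_jt^{-2}.
\]
For $\sigma\ge K$, estimate \eqref{eq:P3} and $\partial_t\omega\ge0$ therefore give
\[
\partial_tY+c\mu[R]_W^2\lesssim t^{-2}[R]_W.
\]
Divide by $\mu$ and use Young's inequality. Since $\mu\le1$ and $\mu t\ge\sigma/2$, we obtain
\[
\partial_\sigma Y+c[R]_W^2\lesssim\mu^{-2}t^{-4}\lesssim\sigma^{-4}.
\]
Splitting at $\jp z=\sigma^{1/4}$ gives $Y\lesssim\sigma^{1/4}[R]_W^2+\sigma^{-4}$. Hence $\partial_\sigma Y+c\sigma^{-1/4}Y\lesssim\sigma^{-4}$. As $Y$ is bounded for $\sigma\le K$, it follows that $Y\lesssim\sigma^{-15/4}$.

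By Lemma~\ref{lem:gauss}, $u=\omega^{-1/2}R$ is bounded in $H^4_z$. Thus
\[
[R]_\omega\lesssim\|u\|_{H^1}\lesssim\|u\|_{L^2}^{3/4}\lesssim\sigma^{-45/32},\qquad \|u\|_{L^\infty}\lesssim\|u\|_{L^2}^{5/8}\lesssim\sigma^{-75/64}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:compare}
Estimate \eqref{eq:f3} holds.
\end{lemma}

\begin{proof}
Let $\bar G=S_{\mu t}\Gin$, which is nondegenerate by Lemma~\ref{lem:relax}. The difference $h=G-\bar G$ solves
\[
\partial_th=\mu Q(\bar G,h)+\mu Q(h,G)+t^{-2}\mu^{-1}z\cdot\nabla_yg.
\]
Apply Lemma~\ref{lem:tri} with $W=\jp z^{-8}$. By Lemma~\ref{lem:gauss}, $[G]_W\lesssim1$ and the last term is $O(t^{-2})$ in $\|\cdot\|_*$. Therefore
\[
\partial_t\|h\|_*^2\lesssim\mu\|h\|_*^2+t^{-2}\|h\|_*.
\]
By \eqref{eq:init} and Lemma~\ref{lem:relax}, $\|h(t_0)\|_*\lesssim t_0^{-1}+(\mu t_0)^{1/2}\lesssim t_0^{-1}$. Gr\"onwall's inequality completes the proof.
\end{proof}

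\section{Energy estimates}\label{sec:energy}

\begin{lemma}\label{lem:top}
Under \eqref{eq:boot},
\[
\sup_{y_0}\sum_{|\alpha|=12}\int_{B(y_0,1)}\|G_\alpha\|_\omega^2\dd y\lesssim t^{5/4}.
\]
\end{lemma}

\begin{proof}
Fix $y_0$. For a large constant $L$, set
\[
\Theta=\Theta_0\sigma^{5/4},\qquad W=\omega+\Theta M,\qquad \zeta=\exp\bigl(L\sigma^{-1/4}-\jp{y-y_0}\bigr),
\]
and
\[
E(t)=\sum_{|\alpha|=12}\int\zeta\|G_\alpha\|_W^2\dd y.
\]
Then $E(t_0)\lesssim_L1$ by \eqref{eq:init}. Since $W\lesssim t^{5/4}\omega$, it suffices to show that $E$ stays bounded.

Differentiating \eqref{eq:g}, we find, for $|\alpha|=12$,
\[
\cT G_\alpha=\mu\Gamma(G,G_\alpha)+\mu H_\alpha+J_\alpha,\qquad H_\alpha=\frac12\sum_{0<\beta<\alpha}\binom\alpha\beta\Gamma(G_\beta,G_{\alpha-\beta}).
\]
The term $J_\alpha$ comes from $\nabla_y\mu$ and from the commutator of $\nabla_z$ with $\cT$. It satisfies $|J_\alpha|\lesssim t^{-2}\jp z\sum_{|\beta|=12}|G_\beta|$. Put $\phi_\alpha=G_\alpha/W$ and $\psi_\alpha=\phi_\alpha-\Pi\phi_\alpha$. Since $z\cdot\nabla_y$ integrates to zero,
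\[
E'=\sum_{|\alpha|=12}\iint\Bigl(2\zeta\phi_\alpha\cT G_\alpha-\zeta\phi_\alpha^2\cT W+\phi_\alpha^2W\cT\zeta\Bigr)\dd z\dd y.
\]

\emph{Collision terms.} By Lemma~\ref{lem:decay}, $\Theta^{-1}+\Theta[R]_\omega^2\lesssim\sigma^{-5/4}$. Since $H_\alpha$ is orthogonal to the collision invariants, we may test it with $\psi_\alpha$ in place of $\phi_\alpha$. By \eqref{eq:P1}, \eqref{eq:tri}, and Young's inequality,
\[
2\int\phi_\alpha\bigl(\Gamma(G,G_\alpha)+H_\alpha\bigr)\dd z\le C_2\sigma^{-5/4}\|G_\alpha\|_W^2+C\sum_{0<\beta<\alpha}\|G_\beta\|_*^2[G_{\alpha-\beta}]_W^2.
\]
We have $\partial_t\zeta=-\frac L4\mu\sigma^{-5/4}\zeta$. Thus the choice $L=4C_2$ cancels the first term on the right.

For the sum, Lemma~\ref{lem:fiber} gives $\|G_\beta\|_*\lesssim\sa_{|\beta|}$. Since $W\ge\Theta M$ and $W\ge\omega$, Lemma~\ref{lem:error} gives
\[
[G_\beta]_W^2\lesssim[M_\beta]_W^2+[R_\beta]_W^2\lesssim\Theta^{-1}\sa_{|\beta|}^2+[R_\beta]_\omega^2,\qquad |\beta|\le11.
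\]
Now $\int\mu\Theta^{-1}\dd t\lesssim1$. By \eqref{eq:fiber}, \eqref{eq:prod}, and \eqref{eq:a},
\begin{equation}\label{eq:source}
\int_{t_0}^T\!\!\int\zeta\mu\sum_{0<\beta<\alpha}\|G_\beta\|_*^2[G_{\alpha-\beta}]_W^2\dd y\dd t\lesssim\int e^{-\jp{y-y_0}}\sa_{11}^2\dd y\lesssim1.
\end{equation}

\emph{Transport terms.} The functions $\log\mu$, $\log\Theta$, and $\log\zeta$ have bounded gradients in $y$, and $\partial_t\Theta\ge0$. By Lemma~\ref{lem:fiber}, $|\cT M|\lesssim t^{-2}\jp z^3M$. Hence the terms containing $J_\alpha$, $\cT W$, and $\nabla_y\zeta$ contribute at most
\[
\sum_{|\alpha|=12}\iint\zeta\phi_\alpha^2\Bigl(\bigl(Ct^{-2}\jp z-\tfrac14\lambda_1t^{-5/4}|z|^2\bigr)\omega+Ct^{-2}\jp z^3\Theta M\Bigr)\dd z\dd y.
\]
The coefficient of $\omega$ is at most $Ct^{-2}$. For the last term, $\jp z^{12}M\lesssim\omega$ implies
\[
\jp z^3\Theta M\lesssim\Theta^{1/4}(\Theta M)^{3/4}\omega^{1/4}\le\Theta^{1/4}W\lesssim t^{5/16}W.
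\]
The transport terms therefore contribute at most $Ct^{-3/2}E$. With \eqref{eq:source}, Gr\"onwall's inequality gives $E\lesssim1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:boot}}
\begin{proof}
Lemmas~\ref{lem:fiber} and \ref{lem:top}, together with \eqref{eq:a}, give $\mathcal B_2(T)\lesssim t_0^{-1/8}$. This is at most $1/2$ for large $t_0$.

By Lemma~\ref{lem:decay}, there is $K_1$, independent of $t_0$, such that $\sigma\|R\|_*\le C_H$ for $\sigma\ge K_1$. For $\sigma\le K_1$, write
\[
R=(G-S_{\mu t}\Gin)+(S_{\mu t}\Gin-M[\Gin])+(M[\Gin]-M).
\]
By \eqref{eq:f3}, Lemma~\ref{lem:relax}, and \eqref{eq:f2},
\begin{equation}\label{eq:early}
\sigma\|R\|_*\le C_H+CK_1e^{CK_1}t_0^{-1}.
\end{equation}
This is at most $\frac32C_H$ for large $t_0$.
\end{proof}

\section{Thermalization}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:fiber}}
\begin{proof}
At $t=t_0$ we have $\sigma\le2$. By \eqref{eq:init} and Lemma~\ref{lem:relax}, $\mathcal B_1(t_0)\le C_H+Ct_0^{-1}$ and $\mathcal B_2(t_0)\lesssim t_0^{-3/4}$. Thus \eqref{eq:boot} holds strictly at $T=t_0$ when $t_0$ is large. Since the solution is regular, $\mathcal B_1$ and $\mathcal B_2$ are continuous in $T$. Proposition~\ref{prop:boot} then shows that \eqref{eq:boot} holds for all $T<T_*$.

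We have $f^\sharp(t,z,v)=g(t,v+z/t,z)$ and $m(v+z/t)\le m(v)e^{C|z|}$. The bound on $\mathcal B_2$ therefore controls $N_{12,\lambda_1/4}(f)$ on bounded time intervals. By Lemma~\ref{lem:LWP}, $T_*=\infty$. Estimates \eqref{eq:f1}--\eqref{eq:f3} are contained in Lemmas~\ref{lem:fiber}--\ref{lem:compare}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
Fix one $t_0$ allowed by Theorem~\ref{thm:fiber}, and set $\epsilon_*=\epsilon(t_0)$. The first bound in \eqref{eq:decay} follows from \eqref{eq:short} for $t\le t_0$. For $t\ge t_0$, it follows from \eqref{eq:f1} and $m(y)\le m(v)e^{C|z|}$. Integration in $v$ gives the second bound.

By \eqref{eq:f2}, $U[G]$ converges uniformly in $y$ to a continuous limit $U_\infty(y)\in\cK$, with error $O(t^{-1})$. Let $M_\infty$ be the Maxwellian with these moments, and set $f_\infty(z,y)=\mu(y)M_\infty(y,z)$. Since $t^{-1}\le2\sigma^{-1}$, \eqref{eq:f1} gives
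\[
|G-M_\infty|\le|G-M[G]|+|M[G]-M_\infty|\lesssim\sigma^{-1}e^{-c|z|^2},\qquad t\ge t_0.
\]
This is \eqref{eq:therm} for $t\ge t_0$. For $1\le t\le t_0$, we have $\sigma\le2$, and \eqref{eq:therm} follows from \eqref{eq:decay} and the size of $f_\infty$.

Finally, \eqref{eq:therm} and the continuity of $f_\infty$ show that $f^\sharp(t,z,v)\to f_\infty(z,v)$ pointwise. By \eqref{eq:decay} and dominated convergence, the limit also holds in $L^1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}
\begin{proof}
By uniqueness, the solution does not depend on the choice of $t_0$ in Theorem~\ref{thm:fiber}. Since $Q$ is quadratic, $S_{\epsilon t}F(\cdot,y)=m(y)S_{\mu t}\Gin$. For $t\ge t_0$ and $\epsilon\le\epsilon(t_0)$, Theorem~\ref{thm:fiber} and Lemma~\ref{lem:relax} give
\[
\|G-S_{\mu t}\Gin\|_{L^2}\lesssim\min\bigl(e^{C\sigma}t_0^{-1},\ \sigma^{-1}+t_0^{-1}\bigr)\lesssim(\log t_0)^{-1}.
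\]
Taking $t_1=t_0$ large proves \eqref{eq:approx}.

By \eqref{eq:f2}, we also have $|U_\infty-U[\Gin]|\lesssim t_0^{-1}$. Hence
\[
\int\|\epsilon^{-1}f_\infty(\cdot,v)-M[F(\cdot,v)]\|_{L^1}\dd v\lesssim t_0^{-1}\|m\|_{L^1}.
\]
As $t_0$ is arbitrary, the left-hand side tends to zero with $\epsilon$. Since $f^\sharp(t)\to f_\infty$ in $L^1$, we obtain \eqref{eq:gap}. The integrand in \eqref{eq:gap} is continuous in $v$, which gives the last assertion.
\end{proof}

\end{document}
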